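\documentclass[11pt]{amsart}
\usepackage{amssymb,booktabs,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\im}{\operatorname{Im}}

\title{Quadratic points on modular curves $X_0(N)$ of even level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for even $N$ the modular curve $X_0(N)$ has a quadratic point that is neither a cusp nor a CM point if and only if
$$N\le 36\quad\text{or}\quad N\in\{40,46,48,50\}.$$
The main step is to show that all quadratic points on $X_0(2p)$ are cusps or CM points for every prime $p\ge47$. We obtain the same result for $X_0(3p)$.
\end{abstract}

\maketitle

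\section{Introduction}

The rational points on the curves $X_0(N)$ have been known since the work of Mazur \cite{Maz} and Kenku \cite{Ken}. Quadratic points are harder, because elliptic curves with complex multiplication (CM) produce them at infinitely many levels. We call a point \emph{non-special} if it is neither a cusp nor a CM point. The following is \cite[Conjecture 1.1]{AKMNOV}.

\begin{conj}[Quadratic isogenies conjecture]\label{conj}
Only finitely many curves $X_0(N)$ have a non-special quadratic point.
\end{conj}

Ad\v zaga, Keller, Michaud-Jacobs, Najman, Ozman and Vukorepa \cite{AKMNOV} determined the quadratic points for fifteen levels $N\le127$, continuing \cite{BN,OS,Box,NV}. Najman and Novak \cite{NN} then completed the range $N\le100$. These papers treat one level at a time. In another direction, Turcas \cite{Tur} recently deduced Conjecture \ref{conj}, ineffectively, from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, so far without proofs, of that conjecture and of a triply exponential constant bounding prime isogeny degrees. We use neither, and neither identifies the levels that occur.

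Our main result identifies these levels among all even integers.

\begin{thm}\label{main}
Let $N$ be even. Then $X_0(N)$ has a non-special quadratic point if and only if $N\le36$ or $N\in\{40,46,48,50\}$.
\end{thm}

Most of the work goes into the following theorem.

\begin{thm}\label{main2}
Let $p\ge47$ be prime. Every quadratic point on $X_0(2p)$ or on $X_0(3p)$ is a cusp or a CM point.
\end{thm}

These are the two families singled out in \cite{AKMNOV} for their Diophantine applications. Over any quadratic field, a non-CM Frey curve with a $2$- or $3$-isogeny therefore has irreducible mod $p$ representation for all $p\ge47$. We do not prove Conjecture \ref{conj} in full. In particular, our methods say nothing about the rational points on $X_0^+(p)$.

The proof combines four methods.
\begin{itemize}
\item \emph{Reduction modulo $p$} (Section \ref{sec:modp}). For most $p$, this reduces Theorem \ref{main2} to finding the rational points on $X_0(2p)/w_p$ and $X_0(3p)/w_p$. We use Gross vectors in the manner of Parent \cite{P1} and Bilu, Parent and Rebolledo \cite{BPR}.
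\item \emph{Heights} (Sections \ref{sec:heights} and \ref{sec:large}). For the other primes we prove a height bound that is logarithmic in $p$. Parent \cite{P2} had obtained a bound $O(p^5\log p)$ assuming Brumer's conjecture. We use the local heights of Gross and Zagier \cite{GZ}, with a test function chosen in the spirit of Cohn and Elkies \cite{CE}.
\item \emph{Runge's method} (Section \ref{sec:runge}). This finds the rational points on the two quotients. Hashimoto, Keller and Le Fourn \cite{HKL} proved that those on $X_0(2p)/w_p\cong X_0(4p)^*$ are integral away from $2$. We use their rank $0$ quotients and also treat the prime $2$.
\item \emph{Going down} (Section \ref{sec:gd}), as in \cite{NV,AKMNOV,NN}. This handles the finitely many even levels that remain.
\end{itemize}

Throughout, $K$ is a quadratic field with non-trivial automorphism $\sigma$, and $\Delta=\eta^{24}$.

\section{Heights on $X_0(p)$}\label{sec:heights}

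Let $p>131$ be prime. Write $X=X_0(p)$, $J=J_0(p)$ and $w=w_p$. The fibre of $X$ at $p$ consists of two $j$-lines $Z_\infty\ni\infty$ and $Z_0\ni0$, crossing at the supersingular points. The points reducing to a supersingular invariant $a$ form an annulus. Its thickness is $3$ if $a=0$, is $2$ if $a=1728$, and is $1$ otherwise. Define $\kappa\colon X(\overline\Q_p)\to[0,1]$ to be $0$ on the rest of $Z_\infty$, to be $1$ on the rest of $Z_0$, and to be linear across each annulus. Then $\kappa\circ w=1-\kappa$, and isogenies of degree prime to $p$ preserve $\kappa$. We call a quadratic point $x$ \emph{balanced} if $\kappa(x)+\kappa(x^\sigma)=1$.

For a place $v$ of $\Q$ put
$$h_v=\tfrac1{12}\log^+|j|_v\quad(v\text{ finite}),\qquad h_\infty(z)=-\tfrac12\log\big(\im z\,|\eta(z)|^4\big)>0.$$
A bar denotes the average over embeddings. Up to an additive constant, $h=\sum_v\overline{h_v}$ is the stable Faltings height. An isogeny of degree $n$ changes it by at most $\frac12\log n$. Also $h(wy)-h(y)=(\overline{\kappa(y)}-\frac12)\log p$.

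The aim of this section is to prove the following bound.

\begin{prop}\label{height}
Let $p>7300$ with $p\equiv1\pmod{12}$. Let $x=(E,C)\in X(K)$ be a balanced non-special point such that $E$ is not isogenous to $E^\sigma$ over $\overline\Q$. Then $h(x)\le270+22\log p$.
\end{prop}

We keep these hypotheses throughout the section. We write $h=h(x)=h(wx)$, and we may assume $h>1$.

\subsection{A relation between Hecke translates}

View $T_n$, with $T_p=U_p$, as an effective correspondence of degree at most $\sigma_1(n)$. For $a,b>0$ put $a'=4\pi^2/(pa)$ and
$$\Theta(a,b)=\sum_{n\ge1}\Big(b-\frac1n\Big)e^{-an}\,T_n+\sum_{n\ge1}\Big(\frac{ba'}a+\frac1n\Big)e^{-a'n}\,wT_n .$$
On a newform $f$, the terms involving $b$ cancel by the functional equation of $f$ on the imaginary axis. The other terms sum to $-L(f,1)$. By Kolyvagin--Logachev \cite{KL}, $\Theta(a,b)$ therefore kills $J(\Q)\otimes\mathbb R$. Its action on $J(\overline\Q)\otimes\mathbb R$ does not depend on $(a,b)$. So the formal sum
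\begin{equation}\label{rel}
\sum_yc_y[y]=\Theta\big(\tfrac1{25},\tfrac{13}{100}\big)x+\Theta\big(\tfrac1{10},\tfrac12\big)x^\sigma
\end{equation}
maps to zero in $J(K)\otimes\mathbb R$, with a cusp as base point.

Let $n_y$ be the least index $n$ of a term in which $y$ occurs. For $p\nmid n$ write $T_n=\sum_{m^2\mid n}C_{n/m^2}$, where $C_n$ is the sum over cyclic isogenies of degree $n$. Put
$$\phi(n)=(0.13-1/n)e^{-n/25},\qquad c(n)=\sum_{m\ge1}\phi(nm^2).$$
In sums involving $\phi$ we omit arguments divisible by $p$. This does not affect any decimal below.

\begin{lem}\label{coeff}
\begin{enumerate}
\item[(a)] We have $c_y\ge0$ unless $y\in C_nx$ with $n\le4$, and then $c_y=c(n)$. Moreover $-0.8<c(1)<-0.799$, and
$$\sum_{c_y<0}|c_y|\le2.12,\qquad \sum_{c_y<0}|c_y|n_y\le4.2.$$
\item[(b)] We have $\sum_{c_y>0}c_y\le1.3p/24$ and $\sum_{c_y>0}c_y\log n_y\le(1.3p/24)\log p$.
\item[(c)] For every imaginary quadratic order $\mathcal O$ we have $\sum_{\gamma\in\mathcal O\setminus\Z}\phi(\Nm\gamma)>0$.
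\end{enumerate}
\end{lem}

\begin{proof}
(a) By hypothesis, no point of $C_nx$ occurs in a term involving $w$ or $x^\sigma$. We have $\phi(n)>0$ for $n\ge8$, and $c(1),\dots,c(7)$ are approximately
$$-0.7994,\ -0.2495,\ -0.0961,\ -0.0310,\ 0.0022,\ 0.0207,\ 0.0317.$$
In $\Theta(\frac1{10},\frac12)$ only $T_1$ has a negative coefficient. However, $x^\sigma$ occurs in every $T_{m^2}x^\sigma$ with $p\nmid m$, and $\sum_m(\frac12-m^{-2})e^{-m^2/10}=0.016\ldots>0$.

(b) The first sums of the two operators have degrees less than $93.5$ and $65.5$. We have
$$\sum\sigma_1(n)e^{-a'n}\le\frac{\pi^2}{6a'^2},\qquad\sum\frac{\sigma_1(n)}ne^{-a'n}\le\frac{\pi^2}{6a'},$$
so the second sum in $\Theta(a,b)$ has degree at most $p(a+b)/24$. Hence
$$\sum_{c_y>0}c_y\le0.77p/24+161.12\le1.3p/24.$$
Similarly $\sum_{c_y>0}c_yn_y\le p^2/24$. Now use $\log n\le\log p-1+n/p$.

(c) Let $-D$ be the discriminant. If $D>28$, every term is positive. Direct summation gives $0.2\ldots$ for $D=3$, gives $0.7\ldots$ for $D=4$, and gives more than $1$ for the twelve remaining orders.
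\end{proof}

\subsection{Decomposition into local heights}

For finite $v$ let $g_v=i_v+r_v$ be the potential kernel based at the component containing $\infty$. If $y,y'$ lie in the same open disc of the complement of the skeleton, scaled to have radius $1$, then $i_v(y,y')$ is minus the logarithm of their distance. Otherwise $i_v(y,y')=0$. We have $r_v=0$ for $v\ne p$. At $p$ the skeleton has $(p-1)/12$ edges of resistance $\log p$, and $r_p(y,y')\in[0,\log p]$ is the voltage at $y$ when a unit current flows from $y'$ to $Z_\infty$.

Let $g_\infty=G$ be the kernel of $2\pi$ times the inverse of the hyperbolic Laplacian on functions of mean zero, so that $G(z,z')\sim-\log|z-z'|$. We set
$$G(z,\infty)=\lim_{z'\to i\infty}\Big(G(z,z')+\frac6{p+1}\log\im z'\Big),\qquad G(z,0)=G(wz,\infty).$$
On the diagonal we regularise every $g_v$ using the differential
$$\omega=j^{-2/3}(j-1728)^{-1/2}\,dj,$$
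which equals $2\pi i\eta^4dz$ up to a root of unity.

Put $g=\sum_v\overline{g_v}$. The N\'eron--Tate pairing is then given by (see \cite{Gr1})
$$\langle y-0,x-\infty\rangle=\epsilon(y)-g(y,x),\qquad\epsilon(y)=g(y,\infty)+g(x,0)-g(0,\infty).$$

\begin{lem}\label{upper}
We have $\sum_yc_yg(y,x)\le1.3h+0.65\log p+0.65$.
\end{lem}

\begin{proof}
By \eqref{rel}, the sum equals $\sum c_y\epsilon(y)$. As in \cite[II.2]{GZ}, $G(z,\infty)$ is the value at $s=1$ of
$$\frac{2\pi}{2s-1}\cdot\frac{p^sE(pz,s)-E(z,s)}{p^{2s}-1}-\frac6{(p+1)s(s-1)}.$$
Kronecker's limit formula reads $E(z,s)=\frac3\pi\big(\frac1{s-1}+c_0+2h_\infty(z)\big)+O(s-1)$, with $c_0=0.90\ldots$. Put $c_1=\frac6{p+1}\big(c_0-1-\frac{p\log p}{p+1}\big)$. Using the Tate curve at the finite places, we find
\begin{gather*}
g(y,\infty)=\frac{12(p\,h(wy)-h(y))}{p^2-1}+c_1,\\
g(x,0)=g(wx,\infty)+\frac{6\log p}{p-1},\qquad g(0,\infty)=c_1+\frac{6\log p}{p^2-1}.
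\end{gather*}
Thus $\epsilon(y)=\frac{12}{p+1}(h+h(wy)+\vartheta)$ with $|\vartheta|<1$. This is positive, and $h(wy)\le h+\frac12\log(pn_y)$. Now apply Lemma \ref{coeff}(b).
\end{proof}

\subsection{The finite places}

If $x$ reduces to a cusp at $v$, let $q$ be its parameter at that cusp and put $m_v=-\log|q|_v$. Otherwise put $m_v=0$.

\begin{lem}\label{finite}
For finite $v$ we have $\sum_yc_yg_v(y,x)\ge1.598h_v(x)-2.12m_v-\delta_v$. Here $\delta_p=2.12\log p$, $\delta_2=0.03$, and $\delta_v=0$ otherwise.
\end{lem}

\begin{proof}
The term $\delta_p$ accounts for $r_p$, so we consider $i_v$.

Suppose $x$ reduces to a cusp. The points $y\in C_nx$ have parameters $\zeta q^{a/d}$ with $ad=n$. For $1<n\le4$ this gives $i_v(y,x)\le m_v$, with an extra $\log2$ when $v=2$ and $y$ has parameter $-q$. Also $i_v(x,x)\le m_v-2h_v(x)$. The claim follows.

Suppose $x$ reduces to a smooth non-cuspidal point $\bar x$. For $\gamma\in\operatorname{End}(\bar x)\setminus\Z$, let $m(\gamma)$ be the largest value of $-\log|\pi|_v$ such that $\gamma$ lifts modulo $\pi$. For $p\nmid n$, deformation theory gives (\cite[Chapter III]{GZ}, \cite{Con})
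$$i_v(T_nx,x)=\frac12\sum_{\gamma\notin\Z,\ \deg\gamma=n}m(\gamma).$$
The scalars contribute nothing, since by Kodaira--Spencer $\omega$ generates the cotangent space of the deformation space. (On $Z_0$ at $v=p$ it is $p$ times a generator. This decreases $i_v(x,x)$, which is in our favour.) For each $t>0$, the $\gamma$ with $m(\gamma)\ge t$ form a ring together with $\Z$. So they form a disjoint union of sets $\mathcal O\setminus\Z$. Integrating Lemma \ref{coeff}(c) over $t$ gives $\sum_\gamma\phi(\deg\gamma)m(\gamma)\ge0$. All other terms of \eqref{rel} contribute non-negatively.

Finally suppose $v=p$ and $x$ is supersingular. Then $\kappa(x)=\frac12$, and $i_p(x,x)\le0$ because $j$ and $j-1728$ are units. A point $y\in C_nx$ with $1<n\le4$ in the same annulus comes from an endomorphism $\gamma\notin\Z$ of degree $n$. This rotates the circle $\kappa=\frac12$ by $\gamma/\bar\gamma\not\equiv1\pmod p$. Hence $i_p(y,x)=0$.
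\end{proof}

\subsection{The infinite place}

Let $u(z,z')=|z-z'|^2/(4\im z\im z')$. Let $B(z)$ be the ball $u<\frac14$ about $z$, which has area $\pi$. Define $Y(z)$ so that $pY(z)$ is the largest imaginary part in the $\mathrm{SL}_2(\Z)$-orbits of $z$ and $pz$. The height of $z$ above any cusp of $\Gamma_0(p)$, scaled to width $1$, is at most $Y(z)$. Put $\nu(z)=3+\sqrt5\,Y(z)$. Finally, put
$$g_0(u)=\int_u^{1/4}\frac{1-4t}{2t(1+t)}\,dt,\qquad G_0(z,z')=\sum_{\gamma\in\Gamma_0(p)/\pm1}g_0(u(z,\gamma z')),$$
where $g_0(u)=0$ for $u\ge\frac14$.

\begin{lem}\label{green}
At most $\nu(z)$ elements of $\Gamma_0(p)/\pm1$ send a given point into $B(z)$. Moreover
$$-\frac{26}p\log\big(p\sqrt{\nu(z)\nu(z')}\big)\le G(z,z')-G_0(z,z')\le9\sqrt{\nu(z)\nu(z')}.$$
\end{lem}

\begin{proof}
We may assume the given point lies in $B(z)$. The radius $r$ of this ball satisfies $2\cosh r=3$, so none of the elements is hyperbolic. A commutator of two of them has trace $\equiv2\pmod p$ and of size at most $2\cosh4r=47$. Its trace is therefore $2$. So all the elements fix one elliptic point or one cusp. There are at most $3$ of them in the first case and at most $1+\sqrt5\,Y(z)$ in the second.

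Let $\rho_z$ be the density on $X$ obtained from the uniform probability measure on $B(z)$. Then $\|\rho_z\|_2^2\le\sup\rho_z\le\nu(z)/\pi$. Let $V=\pi(p+1)/3$ be the area of $X$. The function $g_0$ has Laplacian $2\pi(\delta_z-\rho_z)$ and integral $I\le\pi/4$. Applying this in each variable gives
$$G(z,z')-G_0(z,z')=\int\rho_z\,G_0(\cdot,z')-\frac{2I}V+2\pi\int_0^\infty\Big(\langle H_t\rho_z,\rho_{z'}\rangle-\frac1V\Big)dt,$$
where $H_t$ is the heat semigroup.

Write $\mu=\sqrt{\nu(z)\nu(z')}$. The first term is symmetric in $z,z'$, so it lies in $[0,\mu/4]$. By Kim--Sarnak \cite{KS}, the spectral gap is at least $\lambda=975/4096$. So the last integrand has size at most $e^{-\lambda t}\mu/\pi$, which proves the upper bound. The integrand is also at least $-1/V$. Using this for $t\le\lambda^{-1}\log(V\mu/\pi)$ proves the lower bound.
\end{proof}

\begin{lem}\label{arch}
We have $\sum_yc_y\overline{G(y,x)}\ge1.598\,\overline{h_\infty(x)}-73\,\overline{Y(x)}-2.82\log p-66$.
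\end{lem}

\begin{proof}
Fix an embedding, represent $x$ by $z$, and write $Y=Y(z)$. We first apply Lemma \ref{green} to $G-G_0$. If $c_y<0$ then $Y(y)\le n_yY$. These terms contribute at least
$$-9\sum_{c_y<0}|c_y|\,\frac{\nu(x)+\nu(y)}2\ge-57.3-63.6Y.$$
In general $\nu(y)\le pn_y\max(\nu(x),\nu(x^\sigma))$. So the terms with $c_y>0$ contribute at least
$$-1.41\big(2\log p+1.1+0.75(Y+Y(x^\sigma))\big).$$

Next, $\sum c_yG_0(y,x)\ge\sum_\gamma c(\det\gamma)g_0(u_\gamma)$, where $u_\gamma=u(z,\gamma z)$. Here $\gamma$ runs, up to sign, over the primitive integer matrices that are upper triangular modulo $p$ and have positive determinant prime to $p$. We split this sum according to the type of $\gamma$.

The regularised term $\gamma=1$ is at least $c(1)(\log2\pi-2h_\infty(z))\ge1.598h_\infty(z)-1.48$.

The elliptic matrices with a given fixed point are the primitive elements of a set $\mathcal O\setminus\Z$. They satisfy $u_\gamma=\rho\,|\operatorname{disc}\gamma|/(4\det\gamma)$, where $\rho$ depends only on $z$ and the fixed point. So $u_\gamma\le\rho$, and $u_\gamma\ge3\rho/16$ when $\det\gamma\le4$. If we replace each $u_\gamma$ by $\rho$, the sum becomes non-negative by Lemma \ref{coeff}(c). This replacement costs at most $\frac12\log\frac{16}3\,|c(\det\gamma)|$ for each $\gamma$ with $\det\gamma\le4$ and $\gamma z\in B(z)$. A hyperbolic $\gamma$ with $\det\gamma\le4$ has $u_\gamma\ge\frac1{16}$, so it costs less than this. By Lemma \ref{green}, the total cost is at most $1.8\nu(z)$.

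A parabolic $\gamma$ with $\det\gamma\le4$ is a translation by some $k/2$ at a cusp. It contributes only if $z$ has height greater than $\frac12$ above that cusp, and there is at most one such cusp. These terms cost at most $0.8\sum_{k\ne0}\log^+(2Y/|k|)\le3.2Y$.

Adding up and averaging over embeddings proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
Put $m=\sum_v\overline{m_v}$. On the standard fundamental domain $h_\infty(z)\ge\frac12\im z-1.1$. Hence
$$2h=h(x)+h(wx)\ge\tfrac p{12}m+\tfrac p2\overline{Y(x)}-1.1,$$
and so $2.12m+73\overline{Y(x)}\le0.04(h+1)$. Lemmas \ref{upper}, \ref{finite} and \ref{arch} now give
$$(1.598-1.3-0.04)h\le68+5.65\log p.\qedhere$$
\end{proof}

\section{Determining the quadratic points}

\subsection{Overview of earlier results}\label{sec:known}

We call $x\in X_0(p)(K)$ \emph{symmetric} if $x^\sigma=w_px$. We use the following results.

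\begin{enumerate}
\item[(i)] Theorem \ref{main} holds for $N\le100$ \cite{BN,OS,NV,AKMNOV,NN}; see Table \ref{tab:even}.
\item[(ii)] For primes $47\le p\le131$, every non-special quadratic point on $X_0(p)$ is symmetric, apart from four points on $X_0(73)$, which are not $\Q$-curves \cite{BN,Box,NV,AKMNOV}.
\item[(iii)] The number of non-special quadratic points on $X_0(N)$ is $0$ for $N=69,75,121,169$, is $2$ for $N=125$, and is $4$ for $N=34,91$. Those on $X_0(65)$ satisfy $x^\sigma=w_{65}x$ \cite{OS,Box,NV,Vuk,BNP,AKMNOV}.
\item[(iv)] The isogeny character $\lambda$ of a non-cuspidal $x\in X_0(p)(K)$ has a signature $(a,b)$, and $\lambda^{12}((\ell))\equiv\ell^{a+b}\pmod p$ for primes $\ell\ne p$. By Oort--Tate theory, $a+b=24-12(\kappa(x)+\kappa(x^\sigma))$. Banwait and Derickx \cite[Table 1]{BD} show that $a+b\in\{6,12,18\}$ if $p>73$, and that $a+b\ne0,24$ if $p=23$.
\item[(v)] If $p>71$ and $\ell\ne2,3,5,p$, then a non-cuspidal $x\in X_0(p)(K)$ and its conjugate do not reduce to the same cusp above $\ell$ \cite[Section 3]{Kam}.
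\item[(vi)] Let $r\in\{2,3,5,7,13\}$, and let $d\ge11$ be a different prime, with $d>23$ if $r\le3$. Then $J_0(rd)$ has a non-zero new quotient of rank $0$ on which $w_d=1$ \cite[Sections 2 and 4]{HKL}.
\end{enumerate}

From now on $r\in\{2,3\}$. Theorem \ref{main2} is the combination of two propositions.

\begin{prop}\label{reduce}
Let $p\ge47$ be prime. If $X_0(rp)$ has a non-special quadratic point, then it has one with $P^\sigma=w_pP$.
\end{prop}

\begin{prop}\label{quotient}
Let $p\ge47$ be prime. Every rational point on $X_0(rp)/w_p$ is a cusp or a CM point.
\end{prop}

Let $P\in X_0(rp)(K)$ be non-special, and let $x_1,x_2\in X_0(p)(K)$ be the images of $P$ and $w_rP$. If both are symmetric, then $P^\sigma=w_pP$. When $r=2$, one symmetric point $(E,C)$ suffices for Proposition \ref{reduce}. Indeed, the isogeny $E\to E^\sigma$ followed by $\sigma$ is an involution on the $K$-rational subgroups of order $2$. There are one or three of these, so one of them is fixed.

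By (ii), this proves Proposition \ref{reduce} for $p\le131$. For $p=73$, note that a non-symmetric $x_i$ would give eight non-symmetric points. We assume $p>131$ in Sections \ref{sec:modp} and \ref{sec:large}.

\subsection{Reduction modulo $p$}\label{sec:modp}

Let $J_e$ be the winding quotient of $J$. The group $J_e(\Q)$ is finite \cite{KL}. Let $J^0\subset J(\overline\Q_p)$ be the group of points reducing to the identity component. Each degree $0$ divisor $e=\sum e_a[a]$ on the supersingular invariants defines a character of $J^0$. Let $L$ be the group of those $e$ that have no component along any newform with $L(f,1)=0$.

Emerton \cite[Theorem 4.13]{Em} shows that the component group of $J$ surjects onto that of $J_e$, so the torus of $J_e$ has character group $L$. He also shows that $J_e(\Q)$ injects into its component group. Hence
\begin{equation}\label{vanish}
\xi\in J(\Q)\cap J^0\ \Longrightarrow\ \xi\mapsto0\text{ in }J_e\ \Longrightarrow\ e(\xi)=1\text{ for all }e\in L,
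\end{equation}
and the second implication holds for every $\xi\in J^0$.

We compute $e(\xi)$ by $p$-adic uniformisation. Consider the union of the two loci $\kappa=0,1$ with one annulus. A degree $0$ divisor $\xi=\sum n_iy_i$ in this region with $\sum n_i\kappa(y_i)=0$ lies in $J^0$, and $e(\xi)=\prod u_e(y_i)^{n_i}$. Here $u_e$ is a theta function satisfying
$$u_e=(1+\varrho)\prod_a(j-a)^{e_a},\qquad|\varrho|<1,\qquad\text{where }\kappa\le\tfrac12.$$
Since $w=-1$ on $J_e$, the product $u_e\cdot(u_e\circ w)$ is constant for $e\in L$ when $w$ preserves the annulus.

Let $H_D$ be the class polynomial of a discriminant $D$ in which $p$ is not split, with conductor prime to $p$. Let $e_D$ be its divisor of zeros modulo $p$. By Gross's formula (\cite[Proposition 13.5]{Gr2}, see also \cite[Section 4]{P1}), every degree $0$ divisor that is a rational combination of the $e_D$ lies in $L$. The sum $\Sigma$ of the supersingular invariants in $\F_p$ is such a combination, since $2\Sigma$ equals $e_{-4p}$ or $e_{-p}+e_{-4p}$.

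\begin{lem}\label{bal}
The points $x_1$ and $x_2$ are balanced.
\end{lem}

\begin{proof}
Suppose not. By (iv), after applying $w$ we have $\kappa(x_i)+\kappa(x_i^\sigma)=\frac12$. Up to conjugation, the two values are $(0,\frac12)$ with $p$ split, or $(\frac14,\frac14)$ with $p$ ramified. In both cases $x_1^\sigma$ and $x_2^\sigma$ lie in the annulus above $1728$, and $p\equiv3\pmod4$. Put $b=287496$, the root of $H_{-16}$. We use
\begin{align*}
H_{-36}(j)&=j^2-153542016j-1790957481984,\\
H_{-64}(j)&=j^2-82226316240j-7367066619912.
\end{align*}
The curves $3$-isogenous to $j=1728$ are the roots of $H_{-36}$, and $H_{-36}(1728)=-2^{18}3^37^411^2$. So $r=2$, and the isogeny reduces to $1+i$.

In the ramified case take $\xi=2(x_1+x_1^\sigma)-3\infty-0$ and $e=e_{-64}-2[b]$. On the annulus, $u_e$ reduces to
$$C=H_{-64}(1728)/(1728-b)^2=-11^4/8.$$
Also $u_e(\infty)\equiv1$ and $u_e(0)\equiv C^2$. So \eqref{vanish} gives $C^2\equiv1$. But $11^8-64=3\cdot19\cdot257\cdot14633$ has no prime factor $p>131$ with $p\equiv3\pmod4$.

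In the split case take $\xi=x_1+x_1^\sigma-x_2-x_2^\sigma$, and put $z=(j-1728)/(j-b)$. The endomorphism $1+i$ rotates the deformation parameter by $\pm i$, and so rotates the circle $\kappa=\frac12$ by $-1$. With $e=[1728]-[b]$ we get $z(x_2)\equiv-z(x_1)$, and these are units. With $e=e_{-36}-2[b]$ we find that
$$\frac{H_{-36}(j)}{(j-b)^2}=\frac{-11051293z^2+11566592z-495616}{3^9}$$
has the same reduction at $x_1$ and $x_2$. So $p$ divides $11566592=2^9\cdot19\cdot29\cdot41$, a contradiction.
\end{proof}

\begin{lem}\label{zero}
Let $x$ be balanced and put $y=wx^\sigma$. Then $\kappa(x)=\kappa(y)$, and $x-y$ maps to $0$ in $J_e$. If $0<\kappa(x)<1$, then $x$ and $y$ lie in the same annulus, above some $a\in\F_p$.
\end{lem}

\begin{proof}
Suppose $0<\kappa(x)<1$. If $p$ is unramified in $K$, the denominator of $\kappa(x)$ forces $a=0$ for both points or $a=1728$ for both. If $p$ is ramified, then $x$ and $x^\sigma$ have the same reduction $a\in\F_p$, and $w$ fixes it. So in all cases $x+x^\sigma-\infty-0\in J(\Q)\cap J^0$. This class differs from $x-y$ by $(1+w)(y-\infty)$, which maps to $0$ in $J_e$.
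\end{proof}

\begin{lem}\label{good}
If $p<7300$ or $p\not\equiv1\pmod{12}$, then every balanced point $x$ is symmetric.
\end{lem}

\begin{proof}
We may assume $\kappa(x)\le\frac12$. By Lemma \ref{zero} and \eqref{vanish}, we have $u_e(x)=u_e(y)$ for all $e\in L$. We must show $x=y$.

Suppose first that two of the thirteen rational CM invariants reduce to distinct supersingular invariants $a_0,a_1$. If $\kappa(x)=0$, take $e=[a_0]-[a_1]$. Then $u_e$ reduces to a M\"obius transformation, so it is injective on the locus $\kappa=0$. Otherwise $x$ lies above $a\in\F_p$, say with $a\ne a_0$. Take $e=\Sigma-(\deg\Sigma)[a_0]$. Then $e_a=1$, so $u_e$ is injective on the annulus.

Such $a_0,a_1$ exist if $p$ is inert for one of the discriminants $-3,-4,-7$. We may therefore assume $p\equiv1,25,37\pmod{84}$. They also exist if $p$ is inert for two of
$$-8,\ -11,\ -19,\ -43,\ -67,\ -163.$$
Indeed, the only $p>131$ in these classes that divide a difference of these six invariants are $193$ and $277$. For those we use $(-11,-19)$ and $(-8,-11)$ respectively. Evaluating Legendre symbols, we find that the only primes below $7300$ that remain are the nine in Table \ref{tab:primes}.

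For these nine, the table lists discriminants $D_0,D_1,D_2,D_3$, of class numbers $1,2,2,3$, in which $p$ is inert. Let $a_0$ be the root of $H_{D_0}$ and put $t=1/(j-a_0)$. For $i=1,2$ and $e=e_{D_i}-2[a_0]$, the function $u_e$ reduces to $1+H_{D_i}'(a_0)t+H_{D_i}(a_0)t^2$. The table shows that
$$W=(H_{D_1}'H_{D_2}-H_{D_1}H_{D_2}')(a_0)\not\equiv0\pmod p.$$
So a linear combination of these two functions and $1$ reduces to $t$, which settles the case $\kappa(x)=0$. Annuli with $a\ne a_0$ are treated as before. For $a=a_0$ take $e=e_{D_3}-e_{D_1}-[a_0]$. Neither $H_{D_1}$ nor $H_{D_3}$ vanishes at $a_0$ modulo $p$, so $e_{a_0}=-1$.
\end{proof}

\subsection{The remaining primes}\label{sec:large}

Put $Q=64$ if $r=2$ and $Q=27$ if $r=3$. We use the coordinate
$$s(z)=Q\big(\Delta(rz)/\Delta(z)\big)^{1/(r-1)}$$
on $X_0(r)$. It satisfies $s\circ w_r=1/s$. The functions $Qs$ and $Q/s$ are integral over $\Z[j]$, and so are $(s(z)/s(dz))^{\pm1}$ for $d$ prime to $r$.

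Put $F_+(y)=-\log s(iy)$ and $c_+=1/r$. For $r=3$ also put $F_-(y)=-\log|s(\frac12+iy)|$ and $c_-=1/12$. These functions are strictly increasing, and
\begin{equation}\label{F}
F_\pm(c_\pm/y)=-F_\pm(y),\qquad|F_\pm(y)-2\pi y+\log Q|\le25e^{-2\pi y}\ \text{ for }y\ge1.
\end{equation}

A real non-special point of $X$ is represented by $iy$ or $\frac12+iy$, according as its discriminant is positive or negative. Let $U_+(y)$ and $U_-(y)$ be the values at these two points of
$$U(z)=\log|\Delta(z)/\Delta(pz)|-6\log p.$$
They vanish at $1/\sqrt p$ and $1/(2\sqrt p)$ respectively, and both are strictly increasing. For $U_+$ this holds because $pE_2(pz)-E_2(z)$ has positive coefficients. For $U_-$, put $\Psi(y)=yE_2(\frac12+iy)-3/\pi$. Then $\Psi(\frac1{4y})=-\Psi(y)$, and the $q$-expansion gives $|\Psi(y)-y+\frac1{4y}|\le1$. So $yU_-'(y)=2\pi(\Psi(py)-\Psi(y))>0$.

\begin{proof}[Proof of Proposition \ref{reduce}]
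By Lemmas \ref{bal} and \ref{good}, we may assume that $p>7300$, that $p\equiv1\pmod{12}$, and that both $x_i$ are balanced. Let $x=(E,C)$ be either of them.

\smallskip
\emph{Case 1: $j(E)$ is not integral above some prime $\ell$.}
Suppose first that $\ell$ splits and $E$ has potentially good reduction at the other prime above $\ell$. Then $E$ is not isogenous to $E^\sigma$. If $\ell\ne p$, then (iv) gives $\alpha^{12}\equiv1$ modulo a prime above $p$, for a quadratic Weil number $\alpha$ of norm $\ell$. So $p\le(\ell^2+\ell+1)^2$. In any case $\ell\ge11$. One of $j(E)$ and $j(E/C)$ has valuation at most $-p$ above $\ell$. Hence $h(x)=h(wx)\ge\frac p{24}\log11$, which contradicts Proposition \ref{height}.

So both $x$ and $x^\sigma$ reduce to cusps. Suppose the cusps are equal. Then $\ell\ne p$ because $x$ is balanced, and (iv) gives $p\mid\ell^{12}-1$. Thus $\ell\ge11$, which contradicts (v). So we may assume that $x$ and $y=wx^\sigma$ both reduce to $\infty$.

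The Hecke operators killing the kernel of $J\to J_e$ form a non-zero saturated ideal of the Hecke algebra. Choose $t$ in this ideal not divisible by $\ell$. By the $q$-expansion principle, $y\mapsto t(y-\infty)$ is a formal immersion at $\infty$ modulo $\ell$. Lemma \ref{zero} gives $t(x-y)=0$, so $x=y$. Thus both $x_i$ are symmetric.

\smallskip
\emph{Case 2: $j(E)$ is integral and $K$ is imaginary.}
Then $s(P)/s(w_pP)$ is a root of unity. The prime $p$ is not inert, since all annuli have thickness $1$ and $x$ is balanced. Kronecker's congruence therefore gives $s(P)\equiv s(w_pP)$ modulo a prime above $p$. So $s(P)=s(w_pP)$ and $E$ has CM, a contradiction.

\smallskip
\emph{Case 3: $j(E)$ is integral and $K$ is real.}
The value of $\Delta(z)/\Delta(pz)$ at $x_i$ has norm $\pm p^{12}$. This means $U(x_i)=U(wx_i^\sigma)$. So $x_i$ is symmetric if its discriminant has the same sign at both real places. We may assume that this fails for both $i$.

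Let $r=2$. Two $2$-isogenous real curves cannot both have negative discriminant. So for a suitable embedding
$$x_1=\tfrac12+iy,\quad x_2=2iy,\quad wx_2^\sigma=\tfrac12+iy',\quad wx_1^\sigma=2iy'.$$
The equations $U_-(y)=U_+(2y')$ and $U_+(2y)=U_-(y')$ force $y=y'$. Then $U(z)=U(2z)$ for $z=\frac12+iy$, that is, $|s(z)|=|s(pz)|$. Both values are negative, so they are equal and $E$ has CM.

Let $r=3$. After applying $w_3$ if necessary, $P=iy$. By monotonicity $w_pP^\sigma=\frac12+iy'$, with $U_+(y)=U_-(y')$. Put $\alpha=y\sqrt p$ and $\beta=y'\sqrt p$. Then $\alpha-1$ and $\beta-\frac12$ have the same sign. Taking norms of $s(P)$ and $s(w_pP)$ gives
$$|F_+(y)+F_-(py')|\le2\log27,\qquad|F_+(py)+F_-(y')|\le2\log27.$$
The product expansion of $s$ and the symmetry in \eqref{F} give $|F_\pm(y)-2\pi(y-c_\pm/y)|\le\log27$ for all $y$. Put $A=\beta-\frac1{3\alpha}$ and $B=\alpha-\frac1{12\beta}$. Then $|A+B/p|$ and $|B+A/p|$ are at most $2.1/\sqrt p$, so $|A|,|B|\le0.03$. If $\alpha\ge1$ then $B\ge\frac56$. If $\alpha\le1$ then $\frac14=\beta B-\alpha A\le0.045$. Both are impossible.
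\end{proof}

\subsection{Runge's method}\label{sec:runge}

Proposition \ref{quotient} follows from the next two lemmas, since $X_0(p)$ has no non-special rational points for $p\ge47$ \cite{Maz}.

\begin{lem}\label{integral}
Let $p\ge47$ be prime. Every non-cuspidal rational point $\bar P$ on $\mathcal Y=X_0(rp)/w_p$ has integral $j$-invariant.
\end{lem}

\begin{proof}
Suppose $\bar P$ reduces to a cusp modulo $\ell$. After applying $w_r$, this cusp is $\infty$. Let $\T$ be the Hecke algebra of $J_{\mathcal Y}$, in which $U_p=-1$. Let $\mathfrak a$ be the ideal of those $t$ for which $tJ_{\mathcal Y}$ is new and of rank $0$. It is saturated, and it is non-zero by (vi).

Let $t\in\mathfrak a\setminus\ell\mathfrak a$. There is a $w_p$-invariant cusp form $f\in\Z[[q]]$ with $\ell\nmid a_1(tf)$. The form $U_rf+w_rf$ has level $p$, which gives
$$v_r(w_rU_rf)\ge\min\big(v_r(f),1+v_r(w_rf)\big).$$
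So after replacing $f$ by $U_r^{2k}f$ with $k$ large, $f$ is integral at all cusps and $tf$ is unchanged. Now $f$ is a N\'eron differential. Hence $y\mapsto t(y-\infty)$ is a formal immersion at $\infty$ modulo $\ell$, and $t(\bar P-\infty)\ne0$.

Let $\mathcal G$ be the group of rational torsion points of $J_{\mathcal Y}$ that reduce to $0$ modulo $\ell$. It is trivial for odd $\ell$ and killed by $2$ for $\ell=2$. So $\ell=2$ and $\mathfrak a/2\mathfrak a$ injects into $\mathcal G$.

We claim that $\mathcal G$ pulls back to $0$ in $J_0(rp)$. A non-zero element of $\mathcal G$ defines an \'etale double cover of $\mathcal Y$, which we twist so that it splits above $\infty$. The element generates a copy of $\mu_2$ over $\Z_2$. So the cover is \'etale over the semistable model at $2$ \cite[6.2.1]{Ray}. At odd primes it is \'etale along the section $\infty$ by Abhyankar's lemma. It therefore splits over $\Z[[q]]$.

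Suppose its pullback to $X_0(rp)$ is connected. The functions on it that are integral over $\Z[j]$ have expansions in $\Z((q))$. By the unbounded denominators theorem \cite{CDT}, it is a congruence cover. It is unramified at the cusps, so by Wohlfahrt's theorem it is given by an even quadratic character modulo $rp$. As $r\le3$, this character is ramified at $p$. The cusps above $w_p\infty$ are then defined over $\Q(\sqrt{\pm p})$ and not over $\Q$. But $w_p\infty$ and $\infty$ have the same image in $\mathcal Y$. This proves the claim.

It follows that $\mathfrak a$ has rank $1$ and that $w_p$ has no fixed points. The latter forces $r=3$ and $p\equiv1\pmod3$. By Jacquet--Langlands, the newforms of level $3p$ correspond to the non-constant eigenfunctions on $\mathcal O^\times\backslash\mathbb P^1(\F_p)$. Here $\mathcal O$ is a maximal order in the definite quaternion algebra of discriminant $3$. Let $\delta$ be the indicator function of the two eigenlines of $\zeta_3\in\mathcal O$. They form a single class, which is fixed by $w_p$. By Waldspurger's theorem \cite{Wal}, each newform occurring in $\delta$ has $L(f,1)\ne0$. So at most one occurs. Hence $(T_2-a)\delta$ is a non-zero constant for some $a\ne3$. But it is supported on at most $8$ of the $p+1$ lines, a contradiction.
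\end{proof}

We state the second lemma in the generality needed for Section \ref{sec:gd}.

\begin{lem}\label{runge}
Let $M\ge47$ be squarefree and prime to $6$, and let $d>1$ divide $M$. No non-special $P\in X_0(rM)(K)$ with $P^\sigma=w_dP$ has integral $j$-invariant.
\end{lem}

\begin{proof}
Suppose $P$ is such a point. All its Atkin--Lehner translates satisfy the same hypotheses. Let $E/K$ be a corresponding curve, and write $s=s(P)$.

\smallskip
\emph{Step 1: the shape of $s$.}
The isogeny $E\to E^\sigma$ matches up the subgroups of order $2$, and also those of order $3$. The group $\operatorname{Gal}(\overline\Q/\Q)$ permutes the matched pairs. From the $2$-torsion we see that the discriminant of $E$, and hence $j-1728$, has square norm. We have
$$j-1728=\frac{64(s+1)(8s-1)^2}s\quad(r=2),\qquad j-1728=\frac{27(27s^2+18s-1)^2}s\quad(r=3).$$
Applying this to $P$ and $w_rP$ shows that $\Nm(s)=m^2$ with $m\in\Q_{>0}$. For $r=2$ it also shows that $S=\Nm(1+s)$ is a square.

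Since $s/s^\sigma$ is a unit, $s=m\varepsilon$ for a unit $\varepsilon\ne\pm1$ of norm $1$. The number $m$ is unchanged by $w_e$ for $e\mid M$, and is inverted by $w_r$. If $m=1$, then $E^\sigma$ is both $r$-isogenous and $d$-isogenous to $E$, which is impossible. So we may assume that $m>1$ is a divisor of $Q$. Writing $T=\varepsilon+\varepsilon^{-1}\in\Z$, we have
$$S=1+mT+m^2.$$
If $K$ is imaginary, then $T\in\{0,\pm1\}$.

\smallskip
\emph{Step 2: an upper bound for $r=2$.}
None of $m^2+1$ and $m^2\pm m+1$ is a square, so $K$ is real. Write $E\colon y^2=x^3+a_2x^2+a_4x$. Then $s+1=a_2^2/4a_4$, so $\Nm(a_4)$ is a square. The three ways of pairing off the roots $\tau_1,\dots,\tau_4$ of the $3$-division polynomial correspond to the cube roots $\rho$ of $s$, through
$$9(\tau_1+\tau_2-\tau_3-\tau_4)^2=16a_4(1+\rho)(2\rho-1)^2.$$
We thus obtain a matching $\rho_i\leftrightarrow\rho_i'$ of the cube roots of $s$ and $s^\sigma$. We also obtain algebraic integers $\xi_i$, permuted by $\operatorname{Gal}(\overline\Q/\Q)$ in the same way as the pairs, with
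$$\xi_i^2=(1+\rho_i)(1+\rho_i').$$
Either $\rho_i\rho_i'$ or $\rho_i/\rho_i'$ is independent of $i$.

In the first case $\rho_i\rho_i'=k\in\Q$ with $k^3=m^2$, so $k\in\{4,16\}$. The elementary symmetric functions $e_1,e_2,e_3\in\Z$ of the $\xi_i$ satisfy
$$e_1^2-2e_2=3(k+1),\qquad e_2^2-2e_1e_3=3(k+1)^2-3k,\qquad e_3^2=S.$$
Hence $8e_1e_3=e_1^4-6(k+1)e_1^2-3(k-1)^2$. So $e_1$ divides $27$ if $k=4$, and divides $675$ if $k=16$. Therefore $|T|<4\cdot10^{10}$, unless $m=64$ and $S=38434753^2$.

In the second case, $\nu=\varepsilon\rho_i'/\rho_i$ is a unit of $K$ of norm $1$ with $\nu^3=\varepsilon$. Put $n=\nu+\nu^{-1}$ and $\vartheta_i=\rho_i/\nu=\rho_i'\nu$. Then $\vartheta_i^3=m$ and $\xi_i^2=1+n\vartheta_i+\vartheta_i^2$. Write $\xi_i=\alpha+\beta\vartheta_i+\gamma\vartheta_i^2$ with $\alpha,\beta,\gamma\in\Q$. Then
$$\alpha^2+2m\beta\gamma=\beta^2+2\alpha\gamma=1,\qquad n=2\alpha\beta+m\gamma^2.$$
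Put $A=\alpha\beta$, $R=A-4m\gamma^2$ and $R_0=m^{1/3}+m^{-1/3}$. These equations give $AR=\alpha^2+\beta^2-1$ and $\alpha(R+m)=\beta(1+mR)$. It follows that
$$4n=9A-R,\qquad A(R_0-R)=\frac{(R+m)(R+1/m)}{R^2+R_0R+R_0^2-3}.$$
For each of the six values of $m$, the fraction is bounded by $20$ in size on the real line and is non-zero at $R_0$.

The $\xi_i$ are integral. If $m$ is not a cube, they are conjugates of an element of $\Z[\sqrt[3]2]$, so $A,R\in\frac12\Z$. If $m$ is a cube, taking traces gives $A,R\in\frac1{36}\Z$. In all cases $|R-R_0|\ge0.01$. Hence $|A|\le2000$, $|R|\le725$ and $|n|<4700$.

We conclude that
\begin{equation}\label{r2}
|T|<1.1\cdot10^{11},\qquad\text{or}\qquad m=64\ \text{ and }\ S=38434753^2.
\end{equation}

\smallskip
\emph{Step 3: an upper bound for $r=3$.}
Write $E\colon y^2+a_1xy+a_3y=x^3$, so that $27(s+1)=a_1^3/a_3$. At the points of order $2$, the function $1+3a_3/(2a_1x)$ takes the values $c_k=\cos(\theta+2\pi k/3)$, where $\cos3\theta=(s-1)/(s+1)$. Choose $\theta'$ for $E^\sigma$ so that the matched values are $c_k'=\cos(\theta'+2\pi k/3)$. Then
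$$u=2\cos(\theta-\theta')-1=\tfrac43\sum c_kc_k'-1$$
is rational, and
$$u^2(u+3)=2+2\cos3(\theta-\theta')=B^2/S,\qquad B=2(m\pm1)\le56.$$
So $n=B/u$ satisfies $n^3=S(3n+B)$ and is an integer.

If $K$ is imaginary, then $S\in\{7,10,13,73,82,91,703,730,757\}$. These numbers are squarefree, so $S\mid n$ and then $S\mid B$, which is false. So $K$ is real. Since $3n+B$ divides $B^3$, we get $-B^3/27\le S\le(B^2+1)^3/27$. Hence
\begin{equation}\label{r3}
-7300<mT<1.2\cdot10^9.
\end{equation}

\smallskip
\emph{Step 4: the real place.}
Suppose $r=2$ and $s<0$. As $S>0$ and $m>1$, both $s$ and $s^\sigma$ lie in $(-4096,-1)$. So $1728<j<7\cdot10^{10}$. The same holds for all the $w_eP$ with $e\mid M$. But these include curves $iy$ and $iMy$, one of which has $j>e^{2\pi\sqrt M}>10^{18}$. This is a contradiction.

So after applying some $w_e$, we have $P=iy$, or else $r=3$ and $P=\frac12+iy$. Let $F,c$ be the corresponding $F_\pm,c_\pm$. If a prime $\ell$ divides $M/d$, then
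$$F(y)+F(dy)=-2\log m=F(\ell y)+F(\ell dy),$$
which contradicts monotonicity. So $d=M\ge47$. We have $|\varepsilon|>1$ and
$$F(c/y)=\log(m|\varepsilon|),\qquad F(dy)=\log(|\varepsilon|/m).$$
In particular $\log(m|\varepsilon|)\ge F(\sqrt{cd})$.

For $r=3$, \eqref{F} now gives $m\varepsilon>2\cdot10^9$ or $m\varepsilon<-9000$. This contradicts \eqref{r3}.

For $r=2$ it gives $\varepsilon/m>10^7$. Then \eqref{F} applies at both $c/y$ and $dy$, and
$$2\pi^2d=\log(64m\varepsilon)\log(64\varepsilon/m),$$
with an error below $10^{-6}$ in each factor. So $\log(64\varepsilon)>30.4$ and $\varepsilon>2\cdot10^{11}$. The second alternative in \eqref{r2} must therefore hold. It gives $d=60.93\ldots$, which is not an integer.
\end{proof}

This completes the proof of Theorem \ref{main2}.

\subsection{Going down}\label{sec:gd}

It remains to deduce Theorem \ref{main}. We need one more lemma.

\begin{lem}\label{extra}
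Let $d$ and $\ell$ be distinct primes. Assume that $\ell\in\{5,7,13\}$ and $d\ge11$, or that $\ell=11$ and $d\ge5$. Then no non-special $P\in X_0(2d\ell)(K)$ satisfies $P^\sigma=w_dP$.
\end{lem}

\begin{proof}
By Lemma \ref{runge}, we may assume that $P$ reduces to $\infty$ above some prime $v$. This prime splits, since $P^\sigma$ reduces to a different cusp. So $P$ has parameter $q\in v\Z_v$, and one of its two images $x$ on $X_0(d\ell)$ has parameter $q^2$.

There is a $w_d$-invariant form $f$ of level $d\ell$ that comes from a rank $0$ quotient, has $a_1=1$, and has algebraic integer coefficients. This follows from (vi) if $\ell\ne11$. If $\ell=11$, take $f_{11}(z)+df_{11}(dz)$, where $f_{11}$ is the newform of level $11$. The $v$-adic integral of $f$ along the rational divisor $x+w_dx-\infty-w_d\infty$ vanishes. But it equals $2\sum a_nq^{2n}/n$, whose first term is strictly the largest.
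\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (i), it suffices to rule out a least even $N>100$ with a non-special point $P\in X_0(N)(K)$. Its proper even divisors appear in Table \ref{tab:even}. So $N=2M$ with $M$ odd, and the proper divisors of $M$ lie in
$$\{1,3,5,7,9,11,13,15,17,23,25\}.$$
By Theorem \ref{main2}, $M$ is composite. So either $17\mid M$, or
$$M\in\{55,65,69,75,77,91,115,121,125,143,161,169,253,299,529\}.$$

By (iii), $M\ne69,75,121,169$. If $17\mid M$, the isogeny class of $P$ gives eight non-special points on $X_0(34)$. If $M=91$ or $125$, it gives eight or four non-special points on $X_0(M)$. Each of these contradicts (iii).

For the other levels we use the genus $2$ curves $X_0(22)$, $X_0(23)$ and $X_0(26)$. Their hyperelliptic involutions are $w_{11}$, $w_{23}$ and $w_{26}$, and their Mordell--Weil groups have orders $25$, $11$ and $21$ \cite{BN}.

\smallskip
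\emph{The case $M=65$.}
By (iii), after changing the subgroup of order $2$ as in Section \ref{sec:known}, we have $P^\sigma=w_{65}P$. By Lemma \ref{runge}, we may assume that $P$ reduces to $\infty$ at some prime. Let $x$ be its image on $X_0(26)$. The rational class $x+x^\sigma-\infty-w_{13}\infty$ has odd order and reduces to $0$, so it is $0$. As $\infty+w_{13}\infty$ is not canonical, $x$ is a cusp, a contradiction.

\smallskip
\emph{The cases $M=11\ell$ with $\ell=5,7,13$.}
Let $x,x'$ be the images of $P,w_\ell P$ on $X_0(22)$. Modulo $2$, this curve consists of two copies of $X_0(11)$ meeting at one point. The five points of $X_0(11)(\F_4)$ are two cusps, one supersingular point, and two ordinary points distinguished by their Frobenius eigenvalues. So $x$ and $x'$ have the same reduction at each prime above $2$. Since $J_0(22)$ has good reduction at $2$ and $J_0(22)(\Q)$ has odd order, we get $x+x^\sigma\sim x'+x'^\sigma$.

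If this class is canonical, then $P^\sigma=w_{11}P$. Otherwise the two divisors are equal, so $x'=x^\sigma$ and $P^\sigma=w_\ell P$. Both contradict Lemma \ref{extra}.

\smallskip
\emph{The cases $M=23\ell$ with $\ell=5,7,11,13,23$.}
Let $x\ne x'$ in $X_0(23)(K)$ be related by a $K$-isogeny of degree prime to $23$. They have the same values of $\kappa$, and $J_0(23)(\Q)$ injects into its component group. So $x+x^\sigma\sim x'+x'^\sigma$. Hence either $x$ is symmetric or $x'=x^\sigma$.

If $\ell\ne23$, then $P$ gives four such points, so all of them are symmetric. Then $P^\sigma=w_{23}P$, which contradicts Lemma \ref{extra}.

If $\ell=23$, we get a curve over $K$ with a point of order $2$ and two rational subgroups of order $23$. It is not supersingular above $23$, since otherwise both subgroups would be the canonical subgroup. As it has no CM, one of the two subgroups gives a non-symmetric point $x$. Then $x^\sigma$ is $2$-isogenous to $x$, so $\kappa(x)=\kappa(x^\sigma)\in\{0,1\}$. This contradicts (iv).
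\end{proof}

\section{Tables}

Table \ref{tab:even} lists all even levels with non-special quadratic points. Table \ref{tab:primes} contains the data used in Lemma \ref{good}.

\begin{table}[ht]
\caption{Non-special quadratic points on $X_0(N)$ for even $N$}\label{tab:even}
\begin{tabular}{lll}
\toprule
$N$ & Curve & Non-special quadratic points\\
\midrule
$2,4,6,8,10,12,16,18$ & genus $0$ & infinitely many\\
$14,20,24,32,36$ & genus $1$ & infinitely many\\
$22,26,28,30,40,46,48,50$ & hyperelliptic & infinitely many \cite{BN}\\
$34$ & plane quartic & two conjugate pairs \cite{OS}\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{The nine primes in Lemma \ref{good}}\label{tab:primes}
\begin{tabular}{rrrrrr}
\toprule
$p$ & $D_0$ & $D_1$ & $D_2$ & $D_3$ & $W\bmod p$\\
\midrule
$709$ & $-8$ & $-24$ & $-32$ & $-23$ & $146$\\
$1201$ & $-11$ & $-52$ & $-91$ & $-44$ & $626$\\
$1873$ & $-163$ & $-15$ & $-20$ & $-652$ & $1524$\\
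$2689$ & $-19$ & $-52$ & $-91$ & $-76$ & $1893$\\
$3217$ & $-163$ & $-15$ & $-20$ & $-652$ & $2741$\\
$4057$ & $-19$ & $-15$ & $-20$ & $-76$ & $2726$\\
$6337$ & $-19$ & $-15$ & $-20$ & $-76$ & $3544$\\
$6553$ & $-11$ & $-15$ & $-20$ & $-44$ & $6090$\\
$6997$ & $-8$ & $-24$ & $-32$ & $-23$ & $103$\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
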